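\documentclass{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{Thm}[equation]{Theorem}
\newtheorem{Prop}[equation]{Proposition}
\newtheorem{Lem}[equation]{Lemma}
\newtheorem{Cor}[equation]{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\CS}{CS}
\DeclareMathOperator{\Mat}{M}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ini}{in}
\DeclareMathOperator{\End}{End}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\bl}{\mathbf{l}}

\begin{document}


\title[The Atiyah conjecture in infinite rank]
{Virtual congruence subgroups of infinite rank and the Atiyah conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be any $p$-adically complete ring without $p$-torsion, and let
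$G$ be a torsion-free finite extension of a closed subgroup of $1+pR$.
We show that $\mathbb{C}[G]$ lies in a division ring of operators
affiliated to the group von Neumann algebra, so that $G$ satisfies the
strong Atiyah conjecture over $\mathbb{C}$.  This removes the
finite-dimensionality from a theorem of Farkas and Linnell, who treated
$R=\Mat_d(\Zp)$.  It follows that the conjecture holds for every
finitely generated torsion-free pro-$p$ group whose graded group
algebra is finitely presented, and in particular for all mild pro-$p$
groups.
\end{abstract}

\maketitle

\section{Introduction} \label{Sintro}

Fix a prime $p$.  We call a ring $R$ with identity \emph{$p$-adic} if
it has no $p$-torsion and $R=\varprojlim R/p^iR$.  Such a ring need not
be commutative, noetherian, or of finite rank over $\Zp$.  For a
positive integer $u$, its congruence subgroup of level $u$ is the
multiplicative group
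\[
\CS(u,R)=1+p^uR,
\]
equipped with the $p$-adic topology.  The classical case is
$R=\Mat_d(\Zp)$.  At the other extreme, $R$ may consist of all
$\Zp$-linear operators on the Tate algebra
$\Zp\langle x_1,\dots,x_d\rangle$.  Then $\CS(u,R)$ contains every
analytic automorphism of the polydisc that is congruent to the identity
modulo $p^u$.

The group ring $K[G]$ and the algebra $\mathcal{U}(G)$ of affiliated
operators, which is recalled below, always refer to $G$ as an abstract
group.  We shall prove

\begin{Thm} \label{Tmain}
Let $R$ be a $p$-adic ring and let $u$ be a positive integer.  Suppose
that $G$ is torsion-free and that some normal subgroup of finite index
in $G$ is isomorphic to a closed subgroup of $\CS(u,R)$.  Then
$\mathbb{C}[G]\subseteq D(G)\subseteq\mathcal{U}(G)$ for some division
ring $D(G)$.
\end{Thm}

In particular, the conclusion holds for every torsion-free compact
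group of units in an ultrametric Banach algebra over $\mathbb{Q}_p$;
take $R$ to be the unit ball.

Farkas and Linnell \cite{FL}, building on Lazard \cite{Lazard}, proved
this for $R=\Mat_d(\Zp)$ with $\overline{\mathbb{Q}}$ in place of
$\mathbb{C}$.  Complex coefficients were supplied by the base change
theorem of Jaikin-Zapirain \cite{JZ}.  By approximation one also
reaches groups that are residually torsion-free compact $p$-adic
analytic, and Fisher and Ng \cite{FN} have recently applied this to
outer automorphism groups.  These arguments need many
finite-dimensional quotients, whereas Theorem \ref{Tmain} needs none.
(Unrelated methods cover locally indicable groups \cite{JL} and
torsion-free subgroups of hyperbolic groups \cite{BMM}.)  The finite
extension in the theorem is the delicate point.  No general principle
carries the Atiyah conjecture up from a subgroup of finite index, and
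the method of Linnell and Schick \cite{LS} relies on torsion-free
elementary amenable quotients.

One consequence can be stated without mentioning $R$.  Let
$g_1,\dots,g_d$ generate a pro-$p$ group $G$, give each $g_i-1$ a
positive integer degree, and filter $\Fp[[G]]$ by the degrees of
monomials in the $g_i-1$.  Write $\gr\Fp[[G]]$ for the associated
graded algebra.  When all the degrees are $1$, this is the usual graded
algebra of the powers of the augmentation ideal.

\begin{Thm} \label{Tprop}
Let $G$ be a finitely generated torsion-free pro-$p$ group.  If
$\gr\Fp[[G]]$ is a finitely presented algebra for some choice of
generators and degrees, then
$\mathbb{C}[G]\subseteq D(G)\subseteq\mathcal{U}(G)$ for some division
ring $D(G)$.
\end{Thm}

The graded algebra is not assumed to be commutative, noetherian, or
even a domain.  The hypotheses hold for the mild pro-$p$ groups of
\cite{Labute,LM,Forre}.  Among these are Galois groups of tamely
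ramified extensions of $\mathbb{Q}$ which, according to the
Fontaine--Mazur conjecture, should have no infinite $p$-adic analytic
quotient.  Our argument also works in characteristic $p$, and gives

\begin{Thm} \label{Tfields}
If $G$ is as in Theorem \ref{Tmain} or Theorem \ref{Tprop} and $K$ is a
field of characteristic $0$ or $p$, then $K[G]$ embeds in a division
ring.
\end{Thm}

The proof in \cite{FL} depends on the completed group ring being
noetherian of finite global dimension, and neither property is
available in infinite rank.  What survives is a graded polynomial ring,
now in infinitely many variables.  It produces a family of valued
division rings, and a concavity property of the Dieudonn\'e determinant
shows that they all compute the von Neumann rank.  To handle the finite
extension, we work modulo a carefully chosen scalar.  All but finitely
many variables then become central and can be inverted, which restores
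Hilbert's syzygy theorem.  The price is that we obtain only approximate
information, and a uniform version of Chouinard's theorem shows that
this is enough.

Here is the analytic setting.  The group von Neumann algebra
$\mathcal{N}(G)$ consists of the bounded operators on $L^2(G)$ that
commute with right translation, and $\mathcal{U}(G)$ consists of the
closed densely defined operators affiliated to it
\cite[\S 8.1]{Lueck02}.  A matrix $A\in\Mat_h(\mathbb{C}[G])$ acts on
$L^2(G)^h$, and its kernel has a real-valued von Neumann dimension.
For torsion-free $G$, the strong Atiyah conjecture asserts that this
dimension is always an integer.  It is equivalent to the statement that
the division closure of $\mathbb{C}[G]$ in $\mathcal{U}(G)$ is a
division ring \cite[Lemma 10.39]{Lueck02}.

\section{Background}

For a $p$-adic ring $R$ and $n\ge0$, set
\[
\Gamma_n=\CS(n+2,R),\qquad \Gamma=\Gamma_0 .
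\]
These are normal subgroups of $R^\times$.  Sending $1+p^{n+2}a$ to
$a+pR$ identifies $\Gamma_n/\Gamma_{n+1}$ with $R/pR$.  Under these
identifications, the $p$-power map
$\Gamma_n/\Gamma_{n+1}\to\Gamma_{n+1}/\Gamma_{n+2}$ is the identity.
(We begin at level $2$ so that this is also true when $p=2$.)

\begin{Lem} \label{Lcompact}
\begin{enumerate}[\normalfont(a)]
\item A torsion-free compact subgroup of $R^\times$ is a pro-$p$ group.
\item Let $G$ be as in Theorem \ref{Tmain}.  Every finitely generated
subgroup $\Delta$ of $G$ is isomorphic to a dense subgroup of a
torsion-free compact group of units in some $p$-adic ring.
\end{enumerate}
\end{Lem}
\begin{proof}
(a) The intersection with $\Gamma$ is an open normal pro-$p$ subgroup.
So the Sylow subgroups for the other primes are finite, hence trivial.

(b) Identify the given normal subgroup $N$ with a closed subgroup of
$\CS(1,R)$.  Each quotient $\CS(1,R)/\CS(j,R)$ has a finite normal
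series with elementary abelian $p$-factors.  Since $\Delta\cap N$ is
finitely generated, its closure $P\subseteq N$ is therefore a finitely
generated pro-$p$ group.  In such a group the $p$-th powers and the
commutators abstractly generate an open subgroup
\cite[Corollary 1.20]{DDMS}.  By iterating this fact, we see that every
homomorphism $P\to\CS(1,R)$ is continuous.  Thus conjugation by an
element of $\Delta$ is continuous on $P$, and it maps $P$ to itself.
It follows that $\Delta P\subseteq G$ is a torsion-free profinite group
in which $P$ is open and $\Delta$ is dense.  Inducing the inclusion
$P\subseteq R^\times$ embeds $\Delta P$ continuously in
$\Mat_j(R)^\times$, where $j=[\Delta P:P]$.
\end{proof}

Next let $E$ be a division ring with a discrete valuation $v$,
valuation ring $\OO_E$ and maximal ideal $\mathfrak{m}$, and assume
that $E^\times/(1+\mathfrak{m})$ is abelian.  For $A\in\Mat_h(E)$ we
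write $\Det A$ for the image of the Dieudonn\'e determinant in
$E^\times/(1+\mathfrak{m})\cup\{0\}$.  For two elements of this set
and a real number $T$, the notation $y\sim_Ty'$ means that either
$y=y'$ or both elements have valuation at least $T$.  The valuation of
a matrix is the least valuation of an entry.

\begin{Lem} \label{Ldet}
Let $A,A'\in\Mat_h(\OO_E)$.
\begin{enumerate}[\normalfont(a)]
\item We have $v(\Det A)\ge0$.  If $A$ is invertible modulo
$\mathfrak{m}$, then $\Det A$ is the determinant of its reduction.
\item If $v(A-A')\ge T$, then $\Det A\sim_T\Det A'$.
\end{enumerate}
\end{Lem}
\begin{proof}
Elementary row and column operations over $\OO_E$ make $A$ diagonal.
This gives (a).  It also shows that $v(A^{-1})>-T$ whenever
$v(\Det A)<T$.  In that case $A^{-1}A'$ reduces to the identity, so
$\Det A=\Det A'$.  Now (b) follows by symmetry.
\end{proof}

\section{The Graded Ring} \label{Sgraded}

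From now on $L$ is a field, complete under a nontrivial discrete
valuation $v$ with rational values, such that $v(p)\ge1$.  We allow
$p=0$ in $L$.  Write $\OO$ for the valuation ring, $t$ for a
uniformizer and $k$ for the residue field.

Lift a basis of $R/pR$ to a family $(e_i)_{i\in I}$ in $R$.  Every
$a\in R$ is uniquely a sum $\sum a_ie_i$ with $a_i\in\Zp$ and
$a_i\to0$.  Attach to each $e_i$ a rational \emph{weight}
$\kappa_i\in[1,3/2]$, using only finitely many different values.  The
choice of basis and weights plays no part until Section \ref{Svirt}.

Take commuting variables $x_i$, and let $\mm$ run over the finitely
supported multi-indices.  For $a\in R$, put
\[
(1+x)^a=\sum_{\mm}\binom{a}{\mm}x^{\mm},\qquad
\binom{a}{\mm}=\prod_i\binom{a_i}{m_i}.
\]
Fix $n$, and extend $1+p^{n+2}a\mapsto(1+x)^a$ to an $L$-linear map
$\alpha\mapsto\widehat\alpha$ from $L[\Gamma_n]$ to the power series
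with bounded coefficients.  For a finite set $J\subseteq I$ and
$m\ge0$, there is a homomorphism $\pi_{J,m}$ from these series to
$L[(\mathbb{Z}/p^m)^J]$.  It kills $x_i$ for $i\notin J$ and sends the
other $1+x_i$ to the standard generators; the series converge because
$x_i^{p^m}$ goes to a multiple of $p$.  Since $\pi_{J,m}$ takes
$(1+x)^a$ to the group element $(a_i)_{i\in J}$, the map
$\alpha\mapsto\widehat\alpha$ is injective.

For real $w>0$, define
\[
v_w\Bigl(\sum c_{\mm}x^{\mm}\Bigr)
=\inf_{\mm}\Bigl(v(c_{\mm})+w\sum_i\kappa_im_i\Bigr),
\qquad v_{n,w}(\alpha)=v_w(\widehat\alpha).
\]
These are versions of the norms used in finite rank by Schneider and
Teitelbaum \cite{ST}.  Among multi-indices of a given total degree
$|\mm|$ we have $\binom{a}{\mm}\to0$.  Hence only finitely many terms
of $\widehat\alpha$ have valuation below any given bound, and $v_w$ is
multiplicative on series with this property.  Moreover, for
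$\alpha\ne0$ the function $w\mapsto v_{n,w}(\alpha)$ is concave and
continuous.  On a compact interval it is piecewise affine, with
finitely many break points, all rational.

Call $w$ \emph{admissible} for $n$ if $0<w\le(n+1)/3$.

\begin{Lem} \label{Lproduct}
If $w$ is admissible and $\alpha,\beta\in L[\Gamma_n]$, then
\[
v_w(\widehat{\alpha\beta}-\widehat\alpha\,\widehat\beta)\ge
v_{n,w}(\alpha)+v_{n,w}(\beta)+w.
\]
\end{Lem}
\begin{proof}
Put $y_i=(1+x_i)^{p^{n+2}}-1$.  The coefficients of $x_i$, $x_i^2$ and
$x_i^3$ in $y_i$ are divisible by $p^{n+1}$, so $v_w(y_i)\ge4w$.  The
product of $1+p^{n+2}a$ and $1+p^{n+2}b$ is transformed into
\[
(1+x)^{a+b+p^{n+2}ab}
=(1+x)^a(1+x)^b\sum_{\bl}\binom{ab}{\bl}y^{\bl}.
\]
When $a$ and $b$ are supported on a fixed finite subset of $I$, the
function $\binom{ab}{\bl}$ is a $\Zp$-valued polynomial of degree at
most $|\bl|$ in each of $a$ and $b$.  Newton interpolation gives
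\[
\binom{ab}{\bl}=\sum_{|\jj|,|\mm|\le|\bl|}
c_{\bl,\jj,\mm}\binom{a}{\jj}\binom{b}{\mm}.
\]
The coefficients are iterated differences at the origin, so they lie in
$\Zp$ and do not depend on the finite subset.  By continuity, the
formula holds for all $a,b\in R$.

The divided power operator
$D_{\mm}=(1+x)^{\mm}\partial^{\mm}/\mm!$ multiplies $(1+x)^a$ by
$\binom{a}{\mm}$, and it lowers $v_w$ by at most $\frac32w|\mm|$.  By
bilinearity,
\[
\widehat{\alpha\beta}=\sum_{\bl}\ \sum_{|\jj|,|\mm|\le|\bl|}
c_{\bl,\jj,\mm}\,y^{\bl}\,(D_{\jj}\widehat\alpha)(D_{\mm}\widehat\beta),
\]
where the sum converges in each coefficient.  The term with $\bl=0$ is
$\widehat\alpha\,\widehat\beta$.  Every other term has valuation at
least $v_{n,w}(\alpha)+v_{n,w}(\beta)+(4w-3w)|\bl|$.
\end{proof}

Say that $L$ is \emph{large} for $w$ if every $w\kappa_i$ lies in
$v(L^\times)$.  For rational $w$, a finite extension of $L$ achieves
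this.  A nonzero element can then be \emph{normalized}, that is, divided
by a power of $t$ so as to have valuation $0$.  The reduction of the
result modulo $t$ is its \emph{symbol}.  Let $X_i$ be the symbol of
$x_i$, and let $S=k[X_i\mid i\in I]$.  For a subgroup $H$ of
$\Gamma_n$, put
\[
\Lambda(H)=\{\alpha\in L[H]\mid v_{n,w}(\alpha)\ge0\},\qquad
S(H)=\Lambda(H)/t\Lambda(H).
\]
Each $x_i$ is the transform of an element of $L[\Gamma_n]$, so Lemma
\ref{Lproduct} yields

\begin{Cor} \label{Cgraded}
For admissible $w$, the function $v_{n,w}$ is a valuation on
$L[\Gamma_n]$, and
\[
v_{n,w}(\alpha\beta-\beta\alpha)\ge v_{n,w}(\alpha)+v_{n,w}(\beta)+w.
\]
If $L$ is large, then $S(H)$ is a subalgebra of $S(\Gamma_n)=S$.
\end{Cor}

We also need the symbols that come from group elements.  If
$a\in R\setminus pR$, let $\kappa(a)$ be the least $\kappa_i$ for which
$a_i$ is a unit, and let
$\ini(a)=\sum_{\kappa_i=\kappa(a)}\overline{a_i}X_i$, a linear form
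over $\Fp$.  If $a\in pR$, put $\kappa(a)=2$.

\begin{Lem} \label{Lsymbol}
\begin{enumerate}[\normalfont(a)]
\item If $2p^jw\le1$, then $v_w((1+x)^{p^ja}-1)\ge p^jw\,\kappa(a)$.
For $a\notin pR$ equality holds, and if $L$ is large the symbol is
$\ini(a)^{p^j}$.
\item If $p^nw\le1/3$, then $v_{0,w}$ restricts to $v_{n,p^nw}$ on
$L[\Gamma_n]$.  If $L$ is large and symbols are taken with respect to
$v_{0,w}$, then $S(\Gamma_n)=k[X_i^{p^n}\mid i\in I]$.
\end{enumerate}
\end{Lem}
\begin{proof}
Modulo $p$ we have $(1+x)^{p^ja}\equiv\prod_i(1+x_i^{p^j})^{a_i}$.  So
$(1+x)^{p^ja}-1$ differs from $\sum a_ix_i^{p^j}$ by terms of valuation
at least $2p^jw$, which proves (a).  For $\alpha\in L[\Gamma_n]$, the
transform at level $0$ is obtained from the transform at level $n$ by
substituting $(1+x_i)^{p^n}-1$ for $x_i$.  These series have valuations
$p^nw\kappa_i$ and algebraically independent symbols $X_i^{p^n}$.  This
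proves (b).
\end{proof}

\section{Completed Rings of Fractions}

Let $w$ be rational and admissible for $n$.  Then $v_{n,w}$ is
discrete, and its associated graded ring is a commutative domain.  Cohn
\cite{Cohn} proved that a ring with a discrete valuation whose graded
ring is an Ore domain embeds in a division ring to which the valuation
extends.  Choose such a division ring for $L[\Gamma_n]$ and complete
it.  For $H\le\Gamma_n$, let $E(H)$ be the closure of the set of
fractions $as^{-1}$ with $a,s\in L[H]$ and $s\ne0$.

Denominators can be moved across, up to a small error.  Put $a_0=a$ and
$a_{j+1}=a_js-sa_j$.  By induction on $m$,
\begin{equation} \label{EOre}
s^{-1}a=\Bigl(\sum_{j<m}a_js^{m-1-j}\Bigr)s^{-m}+s^{-1}a_ms^{-m},
\end{equation}
and Corollary \ref{Cgraded} shows that the last term has valuation at
least $v_{n,w}(s^{-1}a)+mw$.

\begin{Lem} \label{Lfrac}
$E(H)$ is a division ring, and it is determined by the valued ring
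$L[H]$.  Any finite set of its elements can be approximated arbitrarily
well by fractions with a common denominator.  The group
$E(H)^\times/(1+\mathfrak{m})$ is abelian.  If $L$ is large, then $t$
is a uniformizer of $E(H)$ and the residue field is the field of
fractions of $S(H)$.
\end{Lem}
\begin{proof}
Apply \eqref{EOre} to the first factor of
$s_1^{-1}=(s_1^{-1}s_2)s_2^{-1}$.  This approximates $s_1^{-1}$ by a
fraction with denominator $s_2s_1^m$, while
$s_2^{-1}=s_1^m(s_2s_1^m)^{-1}$.  So we have approximate common
denominators.  Together with \eqref{EOre}, this expresses sums and
products of fractions as limits of fractions, by formulas that involve
only $L[H]$.  The first two sentences follow.  Finally, every nonzero
element agrees with a fraction modulo $1+\mathfrak{m}$, and nonzero
elements of $L[H]$ commute modulo $1+\mathfrak{m}$.
\end{proof}

In particular, ranks and valuations of determinants over $E(H)$ do not
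change when $L$ is replaced by a finite extension.  We shall enlarge
$L$ freely.  The next lemma is an analogue of the theorem of Sato and
Kashiwara \cite{SK} that the determinant of a matrix of differential
operators has no poles.

\begin{Lem} \label{LSK}
Assume that $L$ is large and that $A\in\Mat_h(L[\Gamma_n])$ is
invertible over $E(\Gamma_n)$.  Then the symbol of $\Det A$ lies in
$S$.
\end{Lem}
\begin{proof}
We may assume that $A$ has entries in $\Lambda(\Gamma_n)$.  Since $S$
is a unique factorization domain, it suffices to show that the symbol
lies in the localization $S_{(\phi)}$ for each irreducible $\phi\in S$.
We use induction on the valuation of $\Det A$.

If $A$ is nonsingular modulo $t$, apply Lemma \ref{Ldet}(a).  Otherwise
the rows $A_i$ satisfy a relation $\sum c_iA_i\equiv0\pmod t$ with
$c_i\in\Lambda(\Gamma_n)$, and we can arrange that the reduction of
some $c_j$ is not divisible by $\phi$.  Replace $A_j$ by
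$t^{-1}\sum c_iA_i$.  The new matrix has entries in
$\Lambda(\Gamma_n)$, and its determinant $t^{-1}c_j\Det A$ has smaller
valuation.  The symbol of $c_j$ is a unit in $S_{(\phi)}$, so the
induction goes through.
\end{proof}

Now we allow $w$ to vary.

\begin{Prop} \label{Pconcave}
Let $A\in\Mat_h(L[\Gamma_n])$.  As a function of rational admissible
$w$, the quantity $\delta(w)=v_{n,w}(\Det A)$ is either identically
$\infty$, or else finite and concave.
\end{Prop}
\begin{proof}
Fix a compact interval $\mathcal{J}$ of admissible numbers with
rational endpoints.  We claim that for each $T$ there are
$a,s\in L[\Gamma_n]$, with $s\ne0$, such that
\begin{equation} \label{Eapprox}
\Det A\sim_Tas^{-1}\quad\text{for every rational }w\in\mathcal{J}.
\end{equation}
This is clear if $h=1$ or $A=0$.  Otherwise we may assume that
$s_0=A_{11}$ is nonzero.  Then $\Det A=s_0\Det A'$, where $A'$ has
entries $A_{ij}-A_{i1}s_0^{-1}A_{1j}$ for $i,j>1$.  The valuation of a
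fixed nonzero element of $L[\Gamma_n]$ is bounded on $\mathcal{J}$.  So
\eqref{EOre} provides matrices $B_m$ over $L[\Gamma_n]$ such that
$B_ms_0^{-m}\to A'$ uniformly on $\mathcal{J}$.  Apply Lemma
\ref{Ldet}(b), after multiplying by a scalar that makes $A'$ integral
throughout $\mathcal{J}$.  For large $m$ we get
\[
\Det A\sim_Ts_0^{1-m(h-1)}\Det B_m\quad\text{on }\mathcal{J}.
\]
The claim follows by induction on $h$, applied to $B_m$ with a larger
value of $T$.

Let $\psi(w)=v_{n,w}(a)-v_{n,w}(s)$.  By \eqref{Eapprox},
$\min(T,\delta)$ agrees with the continuous function $\min(T,\psi)$.
As $T$ is arbitrary, $\delta$ extends to a continuous function
$\mathcal{J}\to\mathbb{R}\cup\{\infty\}$.

Suppose that $\delta(w_0)<T$.  If $w_0$ is irrational, then
$\delta=\psi$ is affine near $w_0$.  If $w_0$ is rational, make $L$
large for $w_0$.  Lemma \ref{LSK} gives $b\in L[\Gamma_n]$ with
$v_{n,w_0}(a-bs)>v_{n,w_0}(a)$.  This inequality persists near $w_0$,
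and there $\delta(w)=v_{n,w}(b)$, a concave function.  Thus $\delta$ is
concave on each component of the open set where it is finite.  A
concave function on a bounded interval is bounded above, so each
component is also closed in $\mathcal{J}$.  The result follows.
\end{proof}

The rank of a matrix over a division ring is the largest size of an
invertible submatrix.  Hence the rank over $E(\Gamma_n)$ of a matrix
$A$ with entries in $L[\Gamma_n]$ does not depend on the admissible
$w$.  We denote it by $\rk_nA$.

\section{The Limit Formula} \label{Slimit}

In this section $G$ is a compact subgroup of $R^\times$.  Put
$G_n=G\cap\Gamma_n$ and $q_n=[G_0:G_n]$.  For $A\in\Mat_h(L[G_0])$, let
$A_n\in\Mat_{hq_n}(L[G_n])$ be the matrix of left multiplication by $A$
on the right $L[G_n]$-module $L[G_0]^h$, with respect to a transversal.

\begin{Lem} \label{Lindex}
Suppose that $w$ is rational, that $p^nw\le1/3$ and that $L$ is large.
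Use the valuation $v_{0,w}$, and put $H_0=G_0\Gamma_n$.
\begin{enumerate}[\normalfont(a)]
\item $S(H_0)$ is generated by the symbols of the elements $g-1$ with
$g\in H_0\setminus\Gamma_{n+1}$, and it is free of rank $q_n$ over
$k[X_i^{p^n}\mid i\in I]$.  There is a finite set $I_0\subseteq I$ such
that $S(H_0)$ is a polynomial ring in the $X_i^{p^n}$ with
$i\notin I_0$ and finitely many other variables.
\item If $A\in\Mat_h(L[G_0])$, then $\rk_nA_n=q_n\rk_0A$ and
\[
v_{n,p^nw}(\Det A_n)=q_n\,v_{0,w}(\Det A).
\]
\end{enumerate}
\end{Lem}
\begin{proof}
Regard $G_j/G_{j+1}$ as a finite subspace of $R/pR$.  Taking $p$-th
powers shows that these subspaces increase with $j$.  Let $U_j$ be the
$\Fp$-span of the forms $\ini(a)$, as $a$ runs over the nonzero
elements of the $j$-th subspace.  Then $|U_j|=[G_j:G_{j+1}]$ and
$U_j\subseteq U_{j+1}$.

Choose a finite set $I_0$ so that $U_0,\dots,U_{n-1}$ lie in
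$\bigoplus_{i\in I_0}\Fp X_i$, and choose a basis $Y_1,\dots,Y_d$ of
this space that is adapted to the chain.  Let $j(s)$ be the least $j<n$
with $Y_s\in U_j$, or $n$ if there is none.  By Lemma \ref{Lsymbol},
the symbols named in (a) generate the polynomial ring
\[
S'=k[Y_1^{p^{j(1)}},\dots,Y_d^{p^{j(d)}}][X_i^{p^n}\mid i\notin I_0].
\]
It is free over $S(\Gamma_n)$ of rank
$\prod_sp^{n-j(s)}=\prod_{j<n}|U_j|=q_n$.

The group $G_0$ normalizes $E(\Gamma_n)$.  So $\sum gE(\Gamma_n)$,
summed over a transversal for $G_n$ in $G_0$, is a subring of $E(H_0)$
of dimension at most $q_n$ over $E(\Gamma_n)$.  It is therefore a
closed division subring, and hence equals $E(H_0)$.  The residue degree
of $E(H_0)$ over $E(\Gamma_n)$ is at least $q_n$, because of $S'$.  We
conclude that the transversal is a basis, and that the residue field of
$E(H_0)$ is the field of fractions of $S'$.  Since $S(H_0)$ is integral
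over the integrally closed ring $S'$, we have $S(H_0)=S'$.  This proves
(a).

It follows that $A_n$ is the matrix of $A$ acting on $E(H_0)^h$,
regarded as a vector space over $E(\Gamma_n)$.  In view of Lemma
\ref{Lsymbol}(b), this gives the equality of ranks.  For the
determinants, elementary operations reduce us to a single element
$y\in E(H_0)^\times$.  The formula is clear for $y=t$.  The valuation
ring of $E(H_0)$ is free of rank $q_n$ over that of $E(\Gamma_n)$, so
both sides vanish when $y$ has valuation $0$.
\end{proof}

Let $\overline{A}_n$ be the result of applying the augmentation map to
the entries of $A_n$.  It is the matrix of $A$ acting on
$L[G_0/G_n]^h$.

\begin{Prop} \label{Plimit}
Let $K$ be a number field, and let $L$ be a completion of $K$ at a
prime above $p$, with $v(p)=1$.  If $A\in\Mat_h(K[G_0])$, then
\[
\lim_{n\to\infty}(\rk_K\overline{A}_n)/q_n=\rk_0A.
\]
\end{Prop}
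\begin{proof}
We may assume that the coefficients of $A$ are algebraic integers.  The
augmentation of $\alpha$ is the constant term of $\widehat\alpha$, so
\begin{equation} \label{Econst}
v_{n,w}(A_n-\overline{A}_n)\ge w.
\end{equation}
Write $r=\rk_0A$ and $r_n=\rk_K\overline{A}_n$.

For the upper bound we use the integrality of minors, as in L\"uck's
approximation theorem \cite{Lueck94}.  Let $d_1\le\dots\le d_{r_n}$ be
the valuations of the nonzero elementary divisors of $\overline{A}_n$
over $\OO$.  Under every complex embedding of $K$, the rows of
$\overline{A}_n$ have $\ell^1$-norm at most some constant $\beta\ge1$
independent of $n$.  So the norm of a nonzero minor of size $r_n$ is a
nonzero integer of absolute value at most
$\beta^{[K:\mathbb{Q}]hq_n}$.  Consequently $\sum d_j\le Cq_n$, with
$C$ independent of $n$.

Take $w=(n+1)/3$ and diagonalize $\overline{A}_n$ over $\OO$.  By
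\eqref{Econst}, the block of $A_n$ corresponding to those $j$ with
$d_j<w$ is invertible over $E(\Gamma_n)$.  There are thus at most
$\rk_nA_n=q_nr$ such indices, and at most $Cq_n/w$ others.  Hence
\[
r_n/q_n\le r+3C/(n+1).
\]

For the lower bound we pass to a submatrix and assume that $r=h$.  Put
\[
\delta_n(w)=v_{n,w}(\Det A_n)/q_n .
\]
By Proposition \ref{Pconcave} and Lemma \ref{Lindex}, this function is
finite, nonnegative and concave, and
$\delta_n(w)=\delta_0(p^{-n}w)$ for $w\le1/3$.  In particular
$\delta_0$ has a finite limit $\lambda$ at $0$, and both
$\delta_n(1/6)$ and $\delta_n(1/3)$ tend to $\lambda$.  Now fix a
rational $w>1/3$.  Once $w$ is admissible for $n$, concavity gives
\[
\delta_n(w)\le\delta_n(1/3)
+(6w-2)\bigl(\delta_n(1/3)-\delta_n(1/6)\bigr),
\]
and the right side tends to $\lambda$.  On the other hand, column
operations over $\OO$ make $hq_n-r_n$ columns of $\overline{A}_n$
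vanish.  The corresponding columns of $A_n$ have valuation at least
$w$, so $q_n\delta_n(w)\ge w(hq_n-r_n)$.  Therefore
\[
\varlimsup_{n\to\infty}(h-r_n/q_n)\le\lambda/w.
\]
Since $w$ can be taken arbitrarily large, the proof is complete.
\end{proof}

\section{Finite Extensions} \label{Svirt}

Chouinard's theorem \cite{Chouinard} says that a module for a finite
group over $\Fp$, of any dimension, is projective as soon as it is
projective over every elementary abelian subgroup.  We need an
approximate version in which the loss does not depend on the size of
the module.  The first paragraph of the proof is the trace formulation
due to Aljadeff and Ginosar \cite{AG}.

\begin{Lem} \label{LChouinard}
Let $Q$ be a finite $p$-group, and let $Q_0$ be a subgroup containing
all elements of order $p$.  There is a positive integer $\nu$ with the
following property.  Let $k'$ be a field of characteristic $p$, let
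$s\ge0$ and $M>3\nu s$ be integers, and put $\OO'=k'[t]/(t^M)$.  Let
$V$ be an $\OO'[Q]$-module that is free of finite rank over $\OO'$.  If
multiplication by $t^s$ on $V$ factors, as a map of
$\OO'[Q_0]$-modules, through a free module, then $|Q|$ divides the rank
of $V$.
\end{Lem}
\begin{proof}
Let $\mathcal{F}$ be the $\Fp[\tau]$-algebra with noncommuting
generators $y_g$, for $g\in Q$, and relations
$\sum_{g'\in Q_0}y_{gg'}=\tau$.  The group $Q$ acts on it by permuting
the generators.  Left multiplication by $y_1/\tau$ on
$\mathcal{F}[1/\tau]$ is a linear map whose $Q_0$-conjugates sum to the
identity.  By Higman's criterion, $\mathcal{F}[1/\tau]$ is projective
over $\Fp[Q_0]$.  By Chouinard's theorem it is then projective over
$\Fp[Q]$, so the invariant element $1$ is a trace.  After clearing
denominators, we find $\nu\ge1$ and $y\in\mathcal{F}$ with
$\sum_{g\in Q}g(y)=\tau^\nu$.

The hypothesis on $V$ says that $t^s$ is a $Q_0$-trace in
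$\End_{\OO'}(V)$.  Hence there is a $Q$-equivariant ring homomorphism
$\mathcal{F}\to\End_{\OO'}(V)$ with $\tau\mapsto t^s$.  Put $b=\nu s$.
Then $t^b$ is a $Q$-trace, so there are $\OO'[Q]$-maps
\[
V\xrightarrow{\ \iota\ }\OO'[Q]^l\xrightarrow{\ \varrho\ }V
\qquad\text{with }\varrho\iota=t^b.
\]

Let $\mathcal{L}=k'[[t]][Q]^l$, and lift $\iota\varrho$ to a
$Q$-equivariant endomorphism $\phi$ of $\mathcal{L}$.  Ignoring the
action of $Q$, also lift $V$ to a free $k'[[t]]$-module and
$\iota,\varrho$ to linear maps $\tilde\iota,\tilde\varrho$.  Then
\[
\epsilon=\tilde\iota\,(\tilde\varrho\tilde\iota)^{-1}\tilde\varrho
\]
is an idempotent on $\mathcal{L}[1/t]$ with the same rank as $V$.  We
have
\[
\epsilon\mathcal{L}\subseteq t^{-b}\mathcal{L},\qquad
(t^{-b}\phi-\epsilon)\mathcal{L}\subseteq t^{M-2b}\mathcal{L}.
\]
Because $M>3b$, the operators $t^{-b}\phi$ and $\epsilon$ preserve the
lattice $\mathcal{L}+\epsilon\mathcal{L}$ and agree on it modulo $t$.
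So the characteristic polynomial of $t^{-b}\phi$ has coefficients in
$k'[[t]]$, and the multiplicity of the root $1$ in its reduction is the
rank of $V$.

Finally, $k'((t))[Q]$ has a chain of ideals with $|Q|$ one-dimensional
trivial factors.  This filters $\mathcal{L}[1/t]$, and $t^{-b}\phi$
induces the same map on every factor.  Its characteristic polynomial is
therefore the $|Q|$-th power of a monic polynomial, whose coefficients
must also lie in $k'[[t]]$.  The lemma follows.
\end{proof}

For the rest of this section, $G$ is a \emph{torsion-free} compact
subgroup of $R^\times$.  Put $f=[G:G_0]$ and $\eta=1/(2f)$.  Fix a
transversal $\mathcal{T}$ for $G_0$ in $G$ with $1\in\mathcal{T}$.

We can now specify the basis and the weights.  By Lemma \ref{Lcompact},
$G/G_0$ is a finite $p$-group, and it acts on $R/pR$ by conjugation.
The augmentation ideal $\omega$ of $\Fp[G/G_0]$ satisfies $\omega^f=0$.
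Choose the basis of $R/pR$ so that it contains a basis of each subspace
$\omega^j(R/pR)$.  Put $\kappa_i=1+j\eta$, where $j$ is the largest
integer such that this subspace contains the class of $e_i$.  Then
\begin{equation} \label{Eflag}
\kappa(ge_ig^{-1}-e_i)\ge\kappa_i+\eta\qquad\text{for all }g\in G\Gamma.
\end{equation}
On transforms, conjugation by $g$ is the substitution
$x_i\mapsto(1+x)^{ge_ig^{-1}}-1$.  By Lemma \ref{Lsymbol}(a) it does
not lower $v_{0,w}$ for admissible $w$.  The same is true of $g^{-1}$,
so $G$ acts on $L[\Gamma]$ by isometries.

For $A\in\Mat_h(L[G])$, let $A_0\in\Mat_{hf}(L[G_0])$ be the matrix of
$A$ on the right $L[G_0]$-module $L[G]^h$, with respect to
$\mathcal{T}$.

\begin{Thm} \label{Tdivisible}
For every $A\in\Mat_h(L[G])$, the integer $\rk_0A_0$ is divisible by
$[G:G_0]$.
\end{Thm}
\begin{proof}
\emph{Step 1: the constants.}
The $p$-th powers of the elements of $G\setminus G_0$ form a compact
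set.  It does not contain $1$, because $G$ is torsion-free, so it
misses some $G_m$.  Thus Lemma \ref{LChouinard} applies to $Q=G/G_m$
and $Q_0=G_0/G_m$ and provides an integer $\nu$.  Choose a finite set
$J\subseteq I$ such that the class of $1+p^2a\in G_0$ in $Q_0$ is
determined by the residues modulo $p^m$ of the $a_i$ with $i\in J$.
Put $c=2p^m|J|$.  Now choose $n\ge m$, and then a rational $w>0$, so
that
\[
\eta p^n>3\nu c,\qquad 3p^{2n+2}w\le1.
\]
Enlarge $L$ so that $\eta w\in v(L^\times)$; in particular, $L$ is
large.  Define integers $s$ and $M$ by
\[
v(t^s)=cw,\qquad v(t^M)=\eta p^nw.
\]
Then $M>3\nu s$.  Also $t^M$ divides $p$, so we may identify $\OO/t^M$
with $k[t]/(t^M)$.

We use the valuation $v_{0,w}$ throughout.  Put $H=G\Gamma_n$ and
$H_0=G_0\Gamma_n$.  Since $G$ acts by isometries,
$\Lambda=\bigoplus_{g\in\mathcal{T}}g\Lambda(H_0)$ is a subring of
$L[H]$.  Set
\[
B=\Lambda/t^M\Lambda,\qquad B_0=\Lambda(H_0)/t^M\Lambda(H_0).
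\]

\emph{Step 2: central variables.}
Let $\gamma_i=1+p^{n+2}e_i$, and let $z_i$ be the normalization of
$\gamma_i-1$.  Its symbol is $X_i^{p^n}$.  We claim that $z_i$ is
central in $B$.

For $g\in H$, put $b=ge_ig^{-1}-e_i$.  The transform of
$g\gamma_ig^{-1}-\gamma_i$ is
\begin{equation} \label{Ecomm}
(1+x)^{p^ne_i}\bigl((1+x)^{p^nb}-1\bigr).
\end{equation}
By \eqref{Eflag} and Lemma \ref{Lsymbol}(a), this has valuation at
least $p^nw(\kappa_i+\eta)$, while $\gamma_i-1$ has valuation
$p^nw\kappa_i$.  Hence $z_i$ commutes with $g$ in $B$.

Suppose further that $g\in\Gamma_j\setminus\Gamma_{j+1}$ with $j\le n$.
Then $b\in p^{j+2}R$, so \eqref{Ecomm} has valuation at least
$p^{n+j+2}w$.  The commutator of $z_i$ with the normalization of $g-1$
therefore has valuation at least
\[
\bigl(p^{n+j+2}-\tfrac32p^n-\tfrac32p^j\bigr)w\ge p^nw,
\]
and it vanishes in $B$.  By Lemma \ref{Lindex}(a), these normalizations
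generate the $\OO$-algebra $B_0$ modulo the nilpotent element $t$.
They thus generate $B_0$, which proves the claim.

\emph{Step 3: a noetherian ring.}
Let $b_1=1,b_2,\dots,b_{q_n}\in B_0$ lift a basis of $S(H_0)$ over
$k[X_i^{p^n}\mid i\in I]$.  The ring $B$ is flat over $k[t]/(t^M)$, so
any lift of a $k$-basis of $B/tB$ is a basis of $B$.  Consequently the
$z_i$ generate a central polynomial ring over $k[t]/(t^M)$, and $B$ is
free over this ring on the finitely many elements $gb_j$ with
$g\in\mathcal{T}$.

The structure constants for this basis involve only finitely many
variables.  Choose a finite set $I_1\supseteq I_0$ that contains their
indices, and let $C$ be the subalgebra generated by $t$, the $gb_j$,
and the $z_i$ with $i\in I_1$.  Then $B$ is the polynomial ring
$C[z_i\mid i\notin I_1]$.  Put
\[
k'=k(z_i\mid i\notin I_1),\qquad B'=C\otimes_kk'.
\]
This is a central localization of $B$, and it is noetherian.  If $B_0'$
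is the corresponding localization of $B_0$, then
$B'=\bigoplus_{g\in\mathcal{T}}gB_0'$.  By Lemma \ref{Lindex}(a),
$B_0'/tB_0'$ is a polynomial ring over $k'$ in finitely many variables.

\emph{Step 4: syzygies.}
Let $r=\rk_0A_0$, and consider the right $\Lambda$-module
\[
W=\Lambda^h\cap A\,L[H]^h=\Lambda(H_0)^{hf}\cap A_0L[H_0]^{hf}.
\]
Since $\Lambda^h/W$ has no $t$-torsion, we have
$W/t^MW\subseteq B^h$ and $W/tW\subseteq S(H_0)^{hf}$.

The $S(H_0)$-module $W/tW$ has rank $r$.  Indeed, the integral vectors
in $A_0E(H_0)^{hf}$ form a direct summand of rank $r$ over the
valuation ring.  Their reductions form an $r$-dimensional space that
contains $W/tW$.  By Lemma \ref{Lfrac}, each such vector is congruent
modulo $t$ to one of the form $A_0a\sigma^{-1}$, with
$a\in L[H_0]^{hf}$ and with $\sigma\in L[H_0]$ of valuation $0$.  Here
$A_0a\in W$, so $W/tW$ spans the space.

Let $W'\subseteq(B')^h$ be the localization of $W/t^MW$.  It is
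finitely generated over $B'$ and flat over $k[t]/(t^M)$.  Choose $d$
larger than the number of variables in $B_0'/tB_0'$, and choose an
exact sequence
\[
0\longrightarrow P\longrightarrow P_{d-1}\longrightarrow\dots
\longrightarrow P_0\longrightarrow W'\longrightarrow0
\]
in which the $P_j$ are finitely generated free $B'$-modules.  Every
term is flat over $k[t]/(t^M)$, so the sequence stays exact modulo $t$.
By Hilbert's syzygy theorem and the Quillen--Suslin theorem, $P/tP$ is
free of some finite rank $\rho$ over $B_0'/tB_0'$.  By flatness, a
basis lifts to a basis of $P$ over $B_0'$.  The rank of each $P_j$ over
$B_0'$ is a multiple of $f$, so
\begin{equation} \label{Erho}
\rho\equiv\pm r\pmod f.
\end{equation}

\emph{Step 5: passage to $Q$.}
Since $n\ge m$, we have $H/(H\cap\Gamma_m)=Q$.  Let $\Omega$ and
$\Omega_0$ be the images of $\Lambda$ and $\Lambda(H_0)$ in $L[Q]$, so
that $\Omega=\bigoplus_{g\in\mathcal{T}}g\Omega_0$.  We claim that
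\begin{equation} \label{Eorder}
\OO[Q_0]\subseteq\Omega_0\subseteq t^{-s}\OO[Q_0].
\end{equation}
The first inclusion is clear.  For the second, let
$\alpha\in\Lambda(H_0)$.  By the choice of $J$, the coefficients of its
image in $L[Q_0]$ are coefficients of $\pi_{J,m}(\widehat\alpha)$.  If
$\jj$ is supported on $J$, then the coefficients of
$\pi_{J,m}(x^{\jj})$ have valuation at least
\[
\sum_{i\in J}\lfloor j_i/p^m\rfloor
\ge\tfrac32p^mw\sum_{i\in J}\lfloor j_i/p^m\rfloor
\ge\tfrac32w|\jj|-cw.
\]
The coefficient of $x^{\jj}$ in $\widehat\alpha$ has valuation at least
$-\frac32w|\jj|$, and \eqref{Eorder} follows.

Put $\OO'=k'[t]/(t^M)$ and $\Omega'=(\Omega/t^M\Omega)\otimes_kk'$, and
define $\Omega_0'$ in the same way.  Restrict the natural map
$B\to\Omega/t^M\Omega$ to $C$, and then extend scalars from $k$ to
$k'$.  This gives a ring homomorphism $B'\to\Omega'$.  (It does not
extend the natural map on $B$, since the inverted variables now go to
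scalars.)  It carries $B_0'$ into $\Omega_0'$ and each
$g\in\mathcal{T}$ to its class in $Q$.  Hence
$\Omega'\cong B'\otimes_{B_0'}\Omega_0'$, and
\[
V=P\otimes_{B'}\Omega'\cong P\otimes_{B_0'}\Omega_0'
\]
is an $\OO'[Q]$-module that is free of rank $\rho$ over $\Omega_0'$.
By \eqref{Eorder}, $V$ is free of rank $\rho|Q_0|$ over $\OO'$, and
multiplication by $t^s$ factors through $\OO'[Q_0]^\rho$.  Lemma
\ref{LChouinard} shows that $|Q|$ divides $\rho|Q_0|$.  In other words
$f$ divides $\rho$, and \eqref{Erho} completes the proof.
\end{proof}

\section{The Atiyah Conjecture}

It remains to assemble the pieces.

\begin{proof}[Proof of Theorem \ref{Tmain}]
By \cite[Lemma 10.39]{Lueck02}, we must show that the kernel of every
matrix over $\mathbb{C}[G]$ has integral von Neumann dimension.  This
dimension can be computed in any subgroup that contains the support of
the matrix.  So it suffices to treat a finitely generated subgroup
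$\Delta$.  By Lemma \ref{Lcompact}, we may change notation and assume
that $\Delta$ is dense in a torsion-free compact subgroup $G$ of
$R^\times$.  Then $\Delta$ is residually finite, hence sofic.  For
sofic groups, the strong Atiyah conjecture over
$\overline{\mathbb{Q}}$ implies the conjecture over $\mathbb{C}$
\cite[Theorem 1.1]{JZ}.  We therefore need only consider
$A\in\Mat_h(K[\Delta])$ with $K$ a number field.

The subgroups $\Delta\cap G_n$ form a descending chain of normal
subgroups with trivial intersection and with finite quotients $G/G_n$.
The matrix of $A$ on $K[G/G_n]^h$ is the matrix of $A_0$ on
$K[G_0/G_n]^{hf}$.  Choose the weights as in Section \ref{Svirt}.  The
approximation theorem \cite[Theorem 1.6]{DLMSY} and Proposition
\ref{Plimit} give
\[
\dim_{\mathcal{N}(\Delta)}\ker A
=\lim_{n\to\infty}
\frac{\dim_K\ker\bigl(A\text{ on }K[G/G_n]^h\bigr)}{[G:G_n]}
=h-\frac{\rk_0A_0}{[G:G_0]}.
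\]
By Theorem \ref{Tdivisible}, this is an integer.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tprop}]
We shall embed $G$ continuously in the units of a $p$-adic ring $R$.
Then $G\cap\CS(1,R)$ is closed, normal and of finite index in $G$, so
Theorem \ref{Tmain} applies.

Let $F=\Zp\langle\langle\xi_1,\dots,\xi_d\rangle\rangle$ be the ring of
power series in noncommuting variables with the given degrees.  Map it
onto $\Zp[[G]]$ by $\xi_i\mapsto g_i-1$.  The kernel $N$ is closed, and
$N\cap pF=pN$ because $\Zp[[G]]$ has no $p$-torsion.  Use a bar for
reduction modulo $p$.  The algebra $\gr\Fp[[G]]$ is the quotient of
$\Fp\langle\xi_1,\dots,\xi_d\rangle$ by the ideal of initial forms of
$\overline{N}$.  By hypothesis, this ideal is generated by the initial
forms of finitely many nonzero elements
$\overline{r}_1,\dots,\overline{r}_l$, with $r_j\in N$.

Choose a positive integer $c$ larger than the degrees of these forms.
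Filter $F$ by open ideals $F_n$, giving $p$ the degree $c$.  Then $r_j$
has the same order in $F$ as $\overline{r}_j$ has in $\overline{F}$.
By successive approximation, an element of $\overline{N}$ of order at
least $n$ is a convergent linear combination of products
$a\overline{r}_jb$ of order at least $n$, where $a$ and $b$ are
monomials.  It therefore lifts to $N\cap F_n$.

Now suppose that $a\in F$ and $pa=b+y$, with $b\in F_{n+c}$ and
$y\in N$.  Then $\overline{y}=-\overline{b}$ has order at least $n+c$.
So $y=y'+py''$ with $y'\in N\cap F_{n+c}$ and $y''\in N$.  It follows
that $p(a-y'')\in F_{n+c}$, whence $a\in F_n+N$.

Let $o$ be the order function of the quotient filtration on $\Zp[[G]]$.
It is finite on nonzero elements because $N$ is closed, and we have
just shown that $o(pa)=o(a)+c$.  So $o$ extends to $\Zp[[G]][1/p]$.
Let $R$ be the $p$-adic completion of the subring on which $o\ge0$.
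This is a $p$-adic ring that contains $\Zp[[G]]$, and the inclusion is
continuous because $F_{cn}$ maps into $p^nR$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tfields}]
We have just seen that the groups of Theorem \ref{Tprop} are among
those of Theorem \ref{Tmain}.  By taking an ultraproduct, it suffices
to embed each finitely generated subring of $K[G]$ in a division ring.
In characteristic $0$, such a subring embeds in $\mathbb{C}[G]$.

In characteristic $p$, Lemma \ref{Lcompact} allows us to assume that
$G$ is a torsion-free compact subgroup of $R^\times$.  Take $L=K((t))$.
By Theorem \ref{Tdivisible}, $A\mapsto(\rk_0A_0)/[G:G_0]$ is an
integer-valued Sylvester matrix rank function on $K[G]$.  Every such
function comes from a homomorphism to a division ring
\cite{Malcolmson}.  The homomorphism is injective, since nonzero
elements have positive rank.
\end{proof}

Section \ref{Svirt} is already needed for natural examples.  By
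\cite{LM}, there is a finite set of odd primes containing $3$ and $7$
such that the maximal $2$-extension of $\mathbb{Q}$ unramified outside
this set has a mild Galois group.  Theorem \ref{Tprop} applies to this
group.  Inertia and Frobenius at $3$ give elements $\tau\ne1$ and
$\sigma$ with $\sigma\tau\sigma^{-1}\tau^{-1}=\tau^2$.  No group $1+4R$
contains such a pair, for a commutator with $\tau$ lies at least two
steps deeper in the congruence filtration than $\tau$, while $\tau^2$
lies exactly one step deeper.

We end with what the method does and does not give when the hypotheses
are relaxed.  If a compact subgroup $G$ of $R^\times$ has no element of
order $p$, then Theorem \ref{Tmain} applies to a Sylow pro-$p$
subgroup.  Its index is the least common multiple of the orders of the
finite subgroups of $G$, so $G$ satisfies the strong Atiyah conjecture
in its form for groups with torsion.  When elements of order $p$ are
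present, we obtain a common denominator for the von Neumann dimensions
but not the conjectured one.  Finally, we have not been able to delete
the word ``closed'' from Theorem \ref{Tmain}.  Doing so would settle the
conjecture for all torsion-free linear groups in characteristic $0$,
which to our knowledge remains open.

\end{document}
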